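\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\newtheorem{definitions}[para]{Definitions}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\numberwithin{equation}{para}

\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\calp{\mathcal P}
\newcommand\calq{\mathcal Q}
\newcommand\tX{\widetilde X}
\newcommand\Av{\mathbf A}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\SL{SL}

\begin{document}

\title{$k$-free groups and the growth of hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every $k$, a closed orientable hyperbolic $3$-manifold
whose fundamental group is $k$-free and whose volume is at most $Ck$, where
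$C$ is an absolute constant. This matches the known lower bound up to a
constant factor. In these manifolds the first Betti number and the least genus
of a surface subgroup are both at least a fixed multiple of the volume.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about how much volume an algebraic condition on the fundamental
group can force a hyperbolic $3$-manifold to have. The condition is the one
studied by Culler and Shalen in \cite{CS}, and we determine the order of
growth of the volume that it forces.

\begin{definitions}
A group is {\it $k$-free} if any $k$ of its elements generate a free subgroup.
We write $V_k$ for the least volume of a closed, orientable hyperbolic
$3$-manifold with $k$-free fundamental group. The {\it systolic genus} of a
closed hyperbolic $3$-manifold $M$ is the least $g\ge2$ for which $\pi_1(M)$
contains the fundamental group of the closed orientable surface of genus $g$.
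\end{definitions}

Lower bounds for $V_k$ are a main source of explicit inequalities between
volume and homology. Agol, Culler and Shalen \cite{ACS} showed that
$V_3>3.08$, and Culler and Shalen \cite{CS} that $V_4>3.44$. Guzman and Shalen
extended the geometric theorem of \cite{CS} to all $k$ in \cite{GS1}, and
showed in \cite{GS2} that $V_4>3.57$ and $V_5>3.77$.

For large $k$ there is a linear lower bound. If $\pi_1(M)$ is $k$-free then
its rank exceeds $k$. When $k\ge2$, the rank is less than $1+\lambda_0\vol M$
for an absolute constant $\lambda_0$, by \cite[Proposition 5.2]{GS3}. Hence
$V_k>k/\lambda_0$. This argument uses very little of the hypothesis, which
also excludes every surface subgroup of genus at most $k/2$, and one might
expect $V_k$ to grow much faster. The best upper bound that we know in the
literature comes from Belolipetsky's work \cite{Bel} on congruence covers of
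arithmetic manifolds (see also \cite{BD}). It gives $V_k=O(k^{3+\epsilon})$
for every $\epsilon>0$.

Our main result is that the linear bound is the truth.

\begin{theorem}\label{main}
There is a constant $C$ such that for every integer $k\ge1$ there is a closed,
orientable hyperbolic $3$-manifold $M$ for which $\pi_1(M)$ is $k$-free and
$\vol M\le Ck$. Thus $k/\lambda_0<V_k\le Ck$ for all $k\ge2$.
\end{theorem}

It will be deduced in Section \ref{end} from the following theorem. For
comparison, the lower bound for systolic genus in \cite{Bel} is of order
$(\vol M)^{1/3-\epsilon}$.

\begin{theorem}\label{genus}
There is a constant $C$ such that for every integer $k\ge1$ there is a closed,
orientable hyperbolic $3$-manifold $M$ with $\vol M\le Ck$ whose first Betti
number and systolic genus are both greater than $k$.
\end{theorem}

\begin{para}
Here is an outline of the proof of Theorem \ref{genus}. We start with a
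directed graph of bounded valence on $N$ vertices, and a system of closed
walks in it called circuits. To each vertex we assign a ``block,'' the
exterior of a bipartite graph in $S^3$. The blocks are glued along punctured
spheres, one for each edge. The result has one boundary torus for each
circuit, and $M$ is a Dehn filling of it. The volume of $M$ is $O(N)$, and its
Betti number is large when there are few circuits.

A $\pi_1$-injective surface of genus $g$ in $M$ can be homotoped into the
union of the filling solid tori and at most $2g-2$ blocks (Section
\ref{surfaces}). Let $A$ be the corresponding set of vertices. Suppose that a
vertex $v\in A$ has at most one edge coming from $A$ or at most one going to
$A$, and that enough of the circuits through $v$ avoid the rest of $A$. Then,
up to homotopy, the block of $v$ contributes only $1$-cells to this union, and
the surface can be pushed off it (Sections \ref{blocks} and \ref{systems}). So
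we need a system of circuits for which every set of at most $cN$ vertices can
be eliminated by such moves, if we also allow ourselves to enlarge the set.

This resembles the removal of erasures in the expander codes of Sipser and
Spielman \cite{SS}. The difficulty is that the circuits must close up. A
random graph has the expansion that we need, but it has almost no closed walks
of bounded length. We use instead many copies of one random graph of constant
size, called chambers, which are indexed by a finite group and joined at
random according to left and right multiplication (Section \ref{graph}). A
walk can be steered inside a chamber. Because left and right multiplication
commute, it can be closed up along a route that is far from the one it has
already taken (Section \ref{loops}). In Section \ref{removal} we remove first
the vertices of $A$ that are scattered thinly among the chambers, and then
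most of the vertices in the chambers that $A$ fills.

Several of these ideas have precedents. Combining a large spectral expander
with a random graph of constant size is the method of Capalbo, Reingold,
Vadhan and Wigderson \cite{CRVW}. Commuting left and right actions are used in
the codes of Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and of
Panteleev and Kalachev \cite{PK}. Costantino and Thurston \cite{CT} glue graph
exteriors along punctured spheres to obtain hyperbolic link complements, and
Freedman and Hastings \cite{FH} build manifolds of high dimension from codes.
\end{para}

\begin{para}
The constant $C$ that we obtain is enormous, and we make no claim about the
existence of $\lim V_k/k$. Our manifolds have short geodesics and are not
constructed as covers of one manifold. In particular we do not answer the
question about towers of covers asked in \cite{BD}.
\end{para}

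\section{General conventions}

\begin{para}
We set $[n]=\{1,\dots,n\}$. Graphs are finite and directed. They may have
multiple edges, but no edge joins a vertex to itself. A {\it walk} follows the
directions of its edges. A {\it path} need not, but has no repeated vertex.
Distances, cycles and connectedness refer to the underlying undirected graph.
A {\it corner} at a vertex $v$ is a pair consisting of an edge into $v$ and an
edge out of $v$.
\end{para}

\begin{para}\label{chernoff}
We use the following form of Chernoff's inequality. Suppose that finitely many
events are revealed one after another, and that the sum of their conditional
probabilities, each given the past, is always at most $\mu$. If $t\ge6\mu$,
then the probability that at least $t$ of them occur is at most
$e^{(e-1)\mu-t}\le2^{-t}$.
\end{para}

\begin{para}\label{LLL}
Consider finitely many independent random variables and finitely many events,
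where the event $E$ is determined by a set of $|E|\ge1$ of the variables.
Suppose that $0<\zeta\le1/2$, and that for each variable
$$\sum\Pr(E)\,e^{2\zeta|E|}\le\zeta,$$
the sum being taken over the events that involve this variable. Then with
positive probability none of the events occurs. This is the Lov\'asz local
lemma \cite[Lemma 5.1.1]{AS} with the weights $x_E=\Pr(E)e^{2\zeta|E|}$.
Indeed, the product of the numbers $1-x_{E'}$, over the events $E'$ sharing a
variable with $E$, is at least $e^{-2\zeta|E|}$.
\end{para}

\begin{para}\label{primitive}
A subpolyhedron $R$ of a compact polyhedron $B$ is {\it primitive} if the
inclusion $R\to B$ extends to a homotopy equivalence defined on a space
obtained from $R$ by attaching cells of dimensions $0$ and $1$. In this case
the components of $R$ are $\pi_1$-injective, and a non-trivial element of
$\pi_1(B)$ stabilizes at most one component of the preimage of $R$ in the
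universal cover. Hence, if $B$ is aspherical, any $\pi_1$-injective map of an
annulus into $B$ which carries the boundary into $R$ is homotopic rel boundary
into $R$.
\end{para}

\section{Blocks}\label{blocks}

In Sections \ref{blocks}--\ref{surfaces} we fix integers $D>s\ge3$.

\begin{para}
A {\it pattern} is a set $\Lambda\subset[D]\times[D]$ which contains every
pair $(i,j)$ with $i\le s$ or $j\le s$. We say that $(i,j)$ lies in {\it row}
$i$ and {\it column} $j$. Let $T=(\RR/D\ZZ)^2$, with coordinates $x,y$, and
let $T_\Lambda$ be the complement in $T$ of the open disks of radius $1/8$
about the points of $\Lambda$. The {\it row strips} of $T$ are the annuli
$|x-i|\le1/4$, and the {\it column strips} are the annuli $|y-j|\le1/4$.

The {\it block} $B=B(\Lambda)$ is obtained from $T_\Lambda\times[0,1]$ by
attaching a $2$-handle along each of the $D$ annuli between the row strips of
$T\times\{0\}$, and along each of the $D$ annuli between the column strips of
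$T\times\{1\}$. It is the exterior in $S^3$ of a connected bipartite graph
with edge set $\Lambda$, and is therefore orientable and irreducible.

The part of the $i$th row strip in $T_\Lambda\times\{0\}$, together with two
disks in the adjacent $2$-handles, forms a sphere with holes
$P_i\subset\partial B$. The $j$th column strip gives a sphere with holes
$P'_j$ in the same way. These surfaces are the {\it faces} of $B$, and each
has at least three boundary circles. The rest of $\partial B$ consists of one
annulus $a_{ij}$ for each $(i,j)\in\Lambda$, which joins $P_i$ to $P'_j$.
\end{para}

\begin{lemma}\label{block lemma}
The block $B$ is homotopy equivalent to a graph. Let $I,J\subset[D]$ satisfy
$\min(|I|,|J|)\le1$. Let $U_0$ be the set of elements of $\Lambda$ which lie
in a row belonging to $I$ or a column belonging to $J$, and let
$U_0\subset U\subset\Lambda$. Suppose that there are $i_0\in[s]-I$ and
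$j_0\in[s]-J$ such that $U-U_0$ meets neither row $i_0$ nor column $j_0$. Then
$$R=\bigcup_{i\in I}P_i\ \cup\ \bigcup_{j\in J}P'_j\ \cup
\bigcup_{(i,j)\in U}a_{ij}$$
is primitive in $B$.
\end{lemma}

\begin{proof}
For any $i_0,j_0\in[s]$, let $\Delta\subset T$ be the square
$$[i_0+\tfrac12,\,i_0+D-\tfrac12]\times[j_0+\tfrac12,\,j_0+D-\tfrac12],$$
and set $\Delta_\Lambda=\Delta\cap T_\Lambda$. Up to homotopy, $B$ is
$T_\Lambda$ with a disk attached along each of the circles $x=i+1/2$ and
$y=j+1/2$. These circles cut $T$ into unit squares, and every unit square
outside $\Delta$ contains a hole. Thus $T_\Lambda$ deformation retracts to the
union of $\Delta_\Lambda$ and the circles. Each circle has exactly one open
arc outside $\Delta$, and these arcs are disjoint, so each disk can be
collapsed from its arc. This shows that the inclusion
$\Delta_\Lambda\times[0,1]\to B$ is a homotopy equivalence, and proves the
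first assertion.

Let $R^+$ be the union of $R$ with the arcs $\{(i,j)\}\times[0,1]$ for
$(i,j)\in(I\times J)-\Lambda$. It suffices to show that $R^+$ is primitive.
For $i\in I$, the part of the $i$th row strip that lies in $\Delta$ is a disk
containing every hole of $P_i$ except the one at $(i,j_0)$. Hence $P_i$
deformation retracts to its intersection with $\Delta_\Lambda\times\{0\}$. The
same holds for columns. By hypothesis, each annulus of $R$ that does not lie
over $\Delta$ meets exactly one face contained in $R$, and is a collar on that
face. Therefore $R^+$ deformation retracts to
$R^0=R^+\cap(\Delta_\Lambda\times[0,1])$.

The projection of $R^0$ to $\Delta_\Lambda$ is a homotopy equivalence onto its
image. Indeed, wherever a row strip crosses a column strip, their intersection
deformation retracts to a circle or a point, and $R^0$ contains the product of
that circle or point with $[0,1]$. Since $\min(|I|,|J|)\le1$, the strips
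indexed by $I$ and $J$ meet $\Delta$ in a union of disjoint disks. So the
image of $R^0$ consists of disjoint disks with holes, and the boundary circles
of some other holes. Such a subset of a disk with holes is primitive.
\end{proof}

\begin{lemma}\label{annuli}
Each face and each annulus $a_{ij}$ is primitive in $B$. Let $f$ be a
$\pi_1$-injective map of an annulus into $B$ which carries each boundary curve
into a face. If the two faces coincide, then $f$ is homotopic rel boundary
into that face. Otherwise the faces are joined by an annulus $a_{ij}$, and
each boundary curve is homotopic within its face into $a_{ij}$.
\end{lemma}

\begin{proof}
Since $s\ge3$, Lemma \ref{block lemma} applies when $|I|+|J|\le2$ and $U=U_0$,
and when $I=J=\emptyset$ and $|U|=1$. This gives the first assertion. By
\ref{primitive} it also gives the second, and shows in the remaining case that
$f$ is homotopic rel boundary into a set $P_i\cup a_{ij}\cup P'_j$. The
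fundamental group of this set is an amalgam over $\pi_1(a_{ij})$, which is
malnormal in both factors. So two distinct vertices of the Bass--Serre tree
that are fixed by the same non-trivial element are adjacent. The last
assertion follows.
\end{proof}

\section{Circuit systems}\label{systems}

\begin{definitions}
A {\it $D$-graph} is a connected graph $G$ whose edges have labels in $[D]$,
such that each vertex has exactly one incoming and one outgoing edge with each
label. An edge is {\it special} if its label is at most $s$, and a corner is
{\it special} if it contains a special edge. The other edges, labels and
corners are {\it ordinary}. A {\it circuit system} in $G$ is a collection of
closed walks, called {\it circuits}, which together traverse each special
corner exactly once and each ordinary corner at most once.
\end{definitions}

\begin{para}\label{manifold}
Let a circuit system be given. The corners at a vertex $v$ that are traversed
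by circuits form a pattern, in which the rows are the incoming edges and the
columns are the outgoing edges. Let $B_v$ be its block. An edge from $u$ to
$v$ determines a face of $B_u$ and a face of $B_v$. The boundary circles of
either face correspond bijectively to the traversals of the edge by circuits.
We glue the two faces by an orientation-reversing PL homeomorphism that
respects these correspondences. As there are only finitely many patterns, the
gluing maps can be taken from a finite list depending only on $D$.

The result is a compact, connected, orientable $3$-manifold $W$. It is
irreducible and aspherical, because the blocks have these properties and the
faces are $\pi_1$-injective. If $G$ has $N$ vertices, then $W$ has a
triangulation with at most $C_DN$ tetrahedra, where $C_D$ depends only on $D$.
Its boundary has one torus for each circuit, made up of the annuli belonging
to the corners of that circuit.

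A Dehn filling $M$ of all these tori is {\it admissible} if the core of each
of the annuli generates the fundamental group of the adjacent solid torus.
There are infinitely many admissible slopes on each torus.

There is a $\pi_1$-surjective map $W\to G$ which sends each boundary torus to
the corresponding circuit. A class in $H^1(G;\QQ)$ that vanishes on all the
circuits therefore pulls back to a class that extends over $M$. Hence
\begin{equation}\label{betti}
b_1(M)\ge DN-N-(\text{the number of circuits}).
\end{equation}
\end{para}

\begin{definitions}\label{removable}
Let $A$ be a set of vertices of $G$, and let $v\in A$. An edge at $v$ is an
{\it $A$-edge} if its other endpoint is in $A$. A corner at $v$ is {\it
engaged} if it belongs to a circuit which traverses some other corner at a
vertex of $A$. We say that $v$ is {\it removable} from $A$ if
\begin{enumerate}[(1)]
\item there is at most one $A$-edge into $v$, or at most one $A$-edge out of
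  $v$;
\item there are at most two special $A$-edges at $v$; and
\item at most $s-3$ of the special corners at $v$ that contain no $A$-edge are
  engaged.
\end{enumerate}
A set $A$ is {\it reducible} if it is contained in a set from which, by
successively deleting removable vertices, one can obtain a set with fewer than
$|A|$ elements.
\end{definitions}

\begin{para}
Let $M$ be an admissible filling. We write $M_A$ for the union of the blocks
$B_v$ with $v\in A$ and all the attached solid tori. A subgroup
$\Pi\le\pi_1(M)$ is {\it carried} by $A$ if, up to conjugacy, its inclusion
factors through the fundamental group of a component of $M_A$. It is then
carried by every set containing $A$.
\end{para}

\begin{lemma}\label{push off}
Suppose that $\Pi$ is non-cyclic and freely indecomposable. If $\Pi$ is
carried by $A$, and $v$ is removable from $A$, then $\Pi$ is carried by
$A-\{v\}$.
\end{lemma}

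\begin{proof}
Let $I$ and $J$ be the sets of labels of the incoming and outgoing $A$-edges
at $v$, and let $U$ be the set of engaged corners at $v$. Every corner of a
circuit that contains an $A$-edge is engaged, so $U\supset U_0$ in the
notation of Lemma \ref{block lemma}. Conditions (2) and (3) of
\ref{removable} exclude at most $s-1$ choices of $i_0$, and at most $s-1$
choices of $j_0$. So the set $R$ in that lemma is primitive in $B_v$.

Suppose that a corner at $v$ belongs to a circuit and is not engaged. The
solid torus of that circuit meets the rest of $M_A$ in a single annulus, to
which it deformation retracts because $M$ is admissible. Let $Z$ be obtained
from $M_{A-\{v\}}$ by discarding all such solid tori. Then $M_A$ deformation
retracts to $Z\cup B_v$, and $Z\cap B_v=R$. Hence the fundamental group of
each component of $M_A$ is a free product of a free group and fundamental
groups of components of $Z$. The Kurosh subgroup theorem gives the conclusion.
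\end{proof}

\section{Surfaces of small genus}\label{surfaces}

We keep the notation of \ref{manifold}. Surfaces in this section are closed,
connected and orientable.

\begin{lemma}\label{few blocks}
Let $f$ be a $\pi_1$-injective map of a surface $S$ of genus $g\ge1$ into $W$.
Then $f$ is homotopic into the union of $\partial W$ and at most $2g-2$
blocks. Furthermore, the interior of $W$ has a complete hyperbolic metric of
finite volume.
\end{lemma}

\begin{proof}
Make $f$ transverse to the faces, with as few curves as possible in their
preimage. Since the faces are $\pi_1$-injective and the blocks are aspherical,
these curves are essential in $S$. At most $2g-2$ of the complementary pieces
have negative Euler characteristic. The others are annuli, because the blocks
have free fundamental groups. By minimality and Lemma \ref{annuli}, the
boundary curves of each annular piece are homotopic within their faces into
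some $a_{ij}$.

An essential closed curve in a face is homotopic into at most one of its
boundary circles. We can therefore move all these curves into $\partial W$
simultaneously, keeping each piece in its block. After this, each annular
piece is homotopic rel boundary into the corresponding $a_{ij}$, by
\ref{primitive}. This proves the first assertion.

The case $g=1$ shows that every subgroup of $\pi_1(W)$ isomorphic to $\ZZ^2$
is peripheral. As $W$ is irreducible, its boundary is a non-empty union of
tori, and $\pi_1(W)$ has a non-abelian free subgroup, the second assertion
follows from Thurston's hyperbolization theorem \cite{Th2}.
\end{proof}

The next lemma is a standard kind of statement about long Dehn fillings.

\begin{lemma}\label{long}
For each $k$ there is an admissible filling $M$ such that $M$ is hyperbolic,
$\vol M<\vol W$, and every $\pi_1$-injective map into $M$ of a surface of
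genus $g$, with $2\le g\le k$, is homotopic into $W$.
\end{lemma}

\begin{proof}
Take admissible fillings $M_i$ whose slopes tend to infinity on every torus.
By Thurston's Dehn filling theorem \cite[Chapters 5 and 6]{Th1}, for large $i$
the manifold $M_i$ is hyperbolic and has smaller volume than $W$. The $M_i$
converge geometrically to the interior of $W$, and the cores of the solid tori
are geodesics whose lengths tend to $0$. Fix $\epsilon>0$ less than the
Margulis constants in dimensions $2$ and $3$, and less than the length of
every closed geodesic in $W$. For large $i$, the $\epsilon$-thin part of $M_i$
is the union of the Margulis tubes about the cores.

Let $f:S\to M_i$ be a map as in the statement. We may take it to be a pleated
surface, and thus $1$-Lipschitz for a hyperbolic metric on $S$. Each point of
the $\epsilon$-thick part of $S$ is the base point of two non-commuting loops
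of length at most some $\rho=\rho(k,\epsilon)$. Its image is therefore within
distance $\rho$ of the thick part of $M_i$. For large $i$, the
$\rho$-neighborhood of the thick part misses the cores, and lies in the image
of a fixed compact subset of the interior of $W$ under a $2$-bi-Lipschitz
embedding isotopic to the inclusion.

Each component $E$ of the thin part of $S$ is an annulus which is mapped into
a Margulis tube. Its boundary curves have bounded length. By the last
paragraph, the classes that they represent in the homology of the
corresponding torus of $\partial W$ belong to a finite set independent of $i$
and $f$. Their difference is a multiple of the filling slope, and so is zero
when $i$ is large. The two curves thus cobound an annulus in the complement of
the core in the tube. Since this complement carries the fundamental group of
the tube, the annulus can be chosen homotopic to $f|E$ rel boundary. Making
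these replacements moves $f$ off the cores.
\end{proof}

\begin{proposition}\label{criterion}
Let $G$ be a $D$-graph on $N$ vertices with a circuit system, and suppose that
every non-empty set of at most $2k$ vertices is reducible. Then there is an
admissible filling $M$ which is hyperbolic, has systolic genus greater than
$k$, and satisfies $\vol M\le2C_DN$.
\end{proposition}

\begin{proof}
Let $M$ be given by Lemma \ref{long}. Straightening a triangulation shows that
$\vol W\le v_3C_DN$, where $v_3<2$ is the volume of a regular ideal
tetrahedron \cite[Chapter 6]{Th1}. Suppose that $\Pi\le\pi_1(M)$ is the group
of a surface of genus between $2$ and $k$. By Lemmas \ref{long} and
\ref{few blocks}, it is carried by a set of at most $2k$ vertices. A smallest
set carrying $\Pi$ is non-empty, because $M_\emptyset$ is a union of disjoint
solid tori. It is therefore reducible. By Lemma \ref{push off}, this
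contradicts its minimality.
\end{proof}

\section{The graph}\label{graph}

\begin{para}\label{parameters}
By property (T), a fixed symmetric generating set of $\SL_3(\ZZ)$ makes the
groups $\SL_3(\ZZ/p\ZZ)$ into a family of expanders \cite{Lub}. Adjoining
copies of the identity and taking all words of a given length, we obtain a
constant $\kappa\in(0,1/2]$ and arbitrarily large integers $n$ with the
following property. For every prime $p$, the group $F=\SL_3(\ZZ/p\ZZ)$ has a
family of elements $a_1,\dots,a_n$, with an involution $i\mapsto\bar\imath$ of
$[n]$ such that $a_{\bar\imath}=a_i^{-1}$, for which
\begin{equation}\label{mixing}
\langle\Av f,f'\rangle\le\lambda\|f\|_2\|f'\|_2+\frac{\|f\|_1\|f'\|_1}{|F|},
\qquad\lambda=n^{-\kappa}.
\end{equation}
Here $f$ and $f'$ are any real functions on $F$, the norms refer to counting
measure, and $\Av$ is the average of either the left translations or the right
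translations by the $a_i$.

A {\it left move} goes from $g\in F$ to $a_ig$, and a {\it right move} goes
from $g$ to $ga_i$. A move is specified by $g$, its side, and its index $i$.
Its reverse has index $\bar\imath$. The moves define a distance on $F$.

Fix an integer $Q\ge4\cdot10^6/\kappa$, and set
$$\ell=20Q,\quad D=\lfloor n^{1/Q}\rfloor,\quad s=\lfloor D^{1/10}\rfloor,
\quad d=D-s,\quad\theta=D^{-1002},\quad\eta=\theta^3.$$
Note that $D^{10^6}\le n^{\kappa/4}\le n^{1/8}$. From now on $n$ is assumed to
be sufficiently large, {\it independently of $p$}. Constants implied by the
notation $O(\cdot)$ depend only on $Q$.
\end{para}

\begin{para}
The {\it model chamber} has vertex set $\{0,\dots,\ell-1\}\times[n]$, and the
first coordinate of a vertex is its {\it level}. For each $t<\ell-1$ and each
of the $d$ ordinary labels, the edges with that label from level $t$ to level
$t+1$ are given by a permutation of $[n]$. A vertex is {\it marked} if it is
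within distance $300$ of a cycle of length at most $300$.

The {\it free walk} chooses at each step an ordinary outgoing edge uniformly
at random. The {\it backward free walk} does the same with incoming edges.
\end{para}

\begin{lemma}\label{chamber}
The permutations defining the model chamber can be chosen so that
\begin{enumerate}[(1)]
\item if $t'-t\ge8Q$, the free walk from any vertex of level $t$ reaches any
  given vertex of level $t'$ with probability between $0.9/n$ and $1.1/n$;
\item every set of $b\le D^2\theta n$ vertices spans at most $(1+1/300)b$
  edges; and
\item at most $n^{1/4}$ vertices are marked.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the permutations uniformly and independently. Each property fails with
probability tending to $0$.

For (1), the transition matrix from one level to the next is the average of
$d$ independent permutation matrices. By the matrix Hoeffding inequality
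\cite[Theorem 1.3]{Tropp}, applied to self-adjoint dilations, its norm on the
vectors of mean zero exceeds $D^{-1/4}$ with probability at most
$2n\exp(-d/(8\sqrt D))$. If this happens at no level, then the probabilities
in (1) differ from $1/n$ by at most $D^{-2Q}\le1/(10n)$.

For (2), set $\epsilon=1/300$. Any $j$ specified edges starting in a given set
of $b$ vertices all end in that set with probability at most $(2b/n)^j$. So
the expected number of sets of size $b$ violating (2) is at most
$$(e\ell n/b)^b\,(2eDb/n)^{(1+\epsilon)b}\le\big(D^2(b/n)^\epsilon\big)^b
\le D^{-b}.$$

For (3), the expected number of cycles of length at most $300$ is
$O(D^{300})$, so the expected number of marked vertices is $O(D^{600})$.
\end{proof}

\begin{para}\label{G}
The graph $G$ has vertex set $F\times(\ZZ/\ell\ZZ)\times[n]$. For each
$g\in F$ it contains a copy $C_g$ of the model chamber, whose edges are called
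{\it internal}. The remaining edges are {\it external}. They are the special
edges from each level to the next, and the ordinary edges from level $\ell-1$
to level $0$. The latter are called {\it junction edges}. Special labels and
odd ordinary labels are assigned to the left side, and even ordinary labels to
the right.

To define the external edges we choose, for each $g\in F$ and each relevant
level $t$ and label $c$, two permutations $\alpha_{g,t,c}$ and $\beta_{g,t,c}$
of $[n]$. For each move from $g$ to $g'$ on the side of $c$, with index $i$,
there is an edge labeled $c$ from $(g,t,\alpha_{g,t,c}(i))$ to
$(g',t+1,\beta_{g',t,c}(i))$. We say that this edge {\it makes} the move.
Since the chambers are connected and the $a_i$ generate $F$ for large $p$, the
graph $G$ is then a $D$-graph.

For $X\subset F$ we write $\tX$ for the set of vertices of the chambers $C_g$
with $g\in X$. The next lemma says that small subgraphs of $G$ are close to
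being forests, apart from the chambers that they fill.
\end{para}

\begin{lemma}\label{sparse}
The permutations in \ref{G} can be chosen so that the following holds. Let
$X\subset F$, and let $Y$ be a set of vertices disjoint from $\tX$, with
$|\tX\cup Y|\le\lambda|F|$. Let $H$ be a subgraph of $G$ with vertex set
$\tX\cup Y$ which has no internal edge in $\tX$. Suppose that each component
of the graph formed by $Y$ and the internal edges of $H$ has at most
$D^2\theta n$ vertices. Then the number $e(H)$ of edges of $H$ satisfies
\begin{equation}\label{excess}
e(H)-|Y|\le|Y|/100+\eta n|X|.
\end{equation}
\end{lemma}

\begin{proof}
Choose the permutations uniformly and independently, and regard those with a
given first index $g$ as one random variable. A {\it potential edge} is a
choice of level, label, move and two endpoints for an external edge. Its
presence prescribes one value of each of two permutations. Since
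$(n-u)!/n!\le(e/n)^u$, any set of potential edges is present with probability
at most the product of their {\it weights}, where each has weight $e^2/n^2$.
The potential edges that could occupy a given half-edge have total weight
$e^2$. Those among them whose other endpoint is marked have total weight at
most $e^2n^{-3/4}$.

Collapse each chamber indexed by $X$ to a single node. Both sides of
(\ref{excess}) are additive over the components of the collapsed graph, so we
need only consider the case where it is connected. For each potential triple
$(X,Y,H)$ of this kind which satisfies the hypotheses but violates
(\ref{excess}), let $E$ be the event that the external edges of $H$ are
present. Writing $x=|X|$ and $y=|Y|$, we have $|E|\le x+y$. We shall apply
\ref{LLL} with $\zeta=1/2$.

Fix $g\in F$. For each event involving $g$, choose a triple defining it, and a
root node in $C_g$. Choose a spanning tree of the collapsed graph which
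contains a spanning tree of each component of the internal part of $H$. Call
an external edge of $H$ a {\it coincidence} if either it is not in the tree,
or it is in the tree and its endpoint farther from the root is a marked vertex
of $Y$. Let $j$ be the number of coincidences. Set $\delta=1$ if the root is a
marked vertex of $Y$, and $\delta=0$ otherwise.

By Lemma \ref{chamber}(2), an internal component with $b\ge300$ vertices has
at most $b/150$ edges outside the tree. A smaller component has at most one,
and if it has one then all its vertices are marked. Hence
$e(H)-(x+y-1)\le j+\delta+y/150$. As (\ref{excess}) fails, we get
$$j>y/300+\eta nx/2+1-\delta.$$
In particular $j\ge2-\delta$ and $x+y\le300j$, and the set $A=\tX\cup Y$ has
at most $3\ell j/\eta$ elements.

We now add up the weights of the possibilities with given $x$, $y$, $j$ and
root. Explore the tree breadth first, listing the half-edges at each node when
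the node is reached. The list has length at most $2D|A|\le D^2j/\eta$. There
are therefore at most $(D^2/\eta)^{300j}$ ways to specify which of its entries
begin edges of the tree. There are at most $4^{x+y}$ ways to specify which
nodes are chambers and which tree edges are coincidences. Summing over the
potential edges contributes a factor of at most $e^2$ for each tree edge, and
a further factor $n^{-3/4}$ if it is a coincidence.

The tree determines $A$. Let $\Omega$ be the total weight of the potential
edges with both ends in $A$. Applying (\ref{mixing}) to the function
$h\mapsto|A\cap C_h|$, which is bounded by $\ell n$, gives
$\Omega=O(D\lambda|A|)$. Thus $\Omega/j\le D^2\lambda/\eta$. The sets of
$j'\le j$ edges outside the tree have total weight at most
$\Omega^{j'}/j'!\le e^j(\Omega/j)^{j'}$. Combining these estimates, and
summing over $x$ and $y$, we find that the events with a given $j$ and a given
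root contribute at most $(D^{10^6}\lambda)^j\le n^{-3\kappa j/4}$ to
$\sum\Pr(E)e^{|E|}$. There are at most $\ell n+1$ possible roots, so the
contribution of all $j\ge4/\kappa$ tends to $0$ as $n\to\infty$.

If $j<4/\kappa$ then $x=0$ and $y=O(1)$. In this case
$\Omega\le e^2Dy^2/n\le n^{-3/4}$, and the bound for each root improves to
$(D^{10^6}n^{-3/4})^j\le n^{-5j/8}$. There are at most $\ell n$ roots, and at
most $n^{1/4}$ when $j=1$. So this contribution also tends to $0$.
\end{proof}

We fix $G$ as in Lemma \ref{sparse}.

\begin{definitions}
A set of vertices is {\it small} if it has at most $|F|/n^2$ elements. An edge
{\it leads from $v$ to} a set $A$ if it is the first edge of a path of length
at most $4$ from $v$ to a vertex of $A-\{v\}$. The set $A$ is {\it closed} if,
for each $v\notin A$, at most two edges lead from $v$ to $A$.

A {\it configuration} is a pair $(X,Y)$, where $X\subset F$ and $Y$ is a set
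of vertices, disjoint from $\tX$, with at most $\theta n$ elements in each
chamber. We call it small or closed if $\tX\cup Y$ is.
\end{definitions}

\begin{lemma}\label{closure}
If $A_0$ is a non-empty set of at most $|F|/n^3$ vertices, there is a small
closed configuration $(X,Y)$ with $A_0\subset\tX\cup Y$ and
$n|X|\le26|A_0|/\theta$.
\end{lemma}

\begin{proof}
For a pair $(X,Y)$, let $H$ be the graph spanned by $\tX\cup Y$, without the
internal edges in $\tX$. Set $\xi=e(H)-|Y|$ and $w=|Y|+\theta n|X|/2$. At the
start let $X$ index the chambers that contain more than $\theta n$ vertices of
$A_0$, and let $Y=A_0-\tX$. Then $w\le|A_0|$ and $\xi-w/10\ge-1.1|A_0|$. We
perform two operations, giving priority to the first.

If a chamber contains $b>\theta n$ vertices of $Y$, add its index to $X$ and
delete those vertices from $Y$. We shall always have $b\le\theta n+7$. So
$\xi$ decreases by at most $b/300$, by Lemma \ref{chamber}(2), while $w$
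decreases by at least $b/2$.

If $\tX\cup Y$ is not closed, take two paths of length at most $4$ which start
at the same vertex outside this set, have different first edges, and meet the
set only at their ends. Add their other vertices, at most $7$ in number, to
$Y$. Each new vertex has valence at least $2$ in the union of the paths, and
some edge of this union ends at an old vertex. So there are more new edges
than new vertices, and $\xi$ increases by at least $1$.

Neither operation decreases $\xi-w/10$. Suppose that $w\le13|A_0|$ before an
operation. Then afterwards $w\le20|A_0|$, so that $\tX\cup Y$ has at most
$2\ell w/\theta\le n|A_0|$ elements and is small. Lemma \ref{sparse} gives
$\xi\le w/100$. Hence $0.09w\le1.1|A_0|$, and again $w\le13|A_0|$. The process
terminates because $G$ is finite, and it ends with the required configuration.
\end{proof}

\begin{lemma}\label{leading}
Let $(X,Y)$ be a small closed configuration, and set $A=\tX\cup Y$. There are
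at most $2.1(|Y|+\eta n|X|)$ pairs $(v,b)$ such that $v\in A$, the edge $b$
leads from $v$ to $A$, and $b$ is not an internal edge in $\tX$.
\end{lemma}

\begin{proof}
Define a {\it link} to be an unoriented path of length between $1$ and $4$
which meets $A$ precisely in its endpoints and is not an internal edge in
$\tX$. Let $m$ be the number of links. The number of pairs in the statement is
at most $2m$. At an interior vertex of a link, both edges of the link lead to
$A$. As $A$ is closed, distinct links have disjoint interiors.

Let $H$ be the union of $A$ and the links, and let $Y'$ be its set of vertices
outside $\tX$. Then $|Y'|\le|Y|+3m$ and $e(H)-|Y'|=m-|Y|$. Each internal
component of $H$ outside $\tX$ has at most $(6D+1)\theta n$ vertices, and $H$
has at most $(6D+1)|A|\le\lambda|F|$ vertices. Lemma \ref{sparse} gives
$m-|Y|\le(|Y|+3m)/100+\eta n|X|$, which implies the assertion.
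\end{proof}

\section{Passages and loops}\label{loops}

\begin{para}
A {\it passage} is a walk in $G$ whose sequence of labels is either
$$(c,\ i,\ c+s)\qquad\text{or}\qquad(D-s+j,\ i,\ j,\ i+s),$$
where $i,j\in[s]$ and $s<c\le D-s$. The corners at the interior vertices of a
passage are special, and inspection shows that every special corner occurs in
exactly one passage. Each special edge lies in $D$ passages. Each ordinary
edge is the first edge of $s$ passages and the last edge of $s$ passages.

We shall complete every passage to a closed walk, using ordinary edges only.
\end{para}

\begin{para}\label{random loop}
The {\it random loop} of a passage is constructed in three steps.

First we extend the passage forward by a free walk until it reaches level $0$,
and backward by a backward free walk until it reaches level $\ell-1$. Either
extension may have length zero. In these extensions the label of a junction
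edge is chosen uniformly among the left labels only. The extended passage
begins and ends with a junction edge. It makes at most four moves, through
elements $h_0,\dots,h_j$ of $F$. All these are left moves, with the possible
exception of either the first or the last.

Next we choose a route from $h_j$ back to $h_0$. Let $a$ and $b$ be
independent, uniformly chosen members of the family $a_1,\dots,a_n$. Suppose
that the first move of the extended passage is a left move. Then for some
$i\le j$ the moves from $h_0$ to $h_i$ are left moves and the others are right
moves. We use the route
$$h_j,\ \ ah_j,\ \dots,\ ah_i,\ \ ah_ib,\ \ h_ib,\ \dots,\ h_0b,\ \ h_0.$$
If the first move is a right move, we use the same construction with left and
right interchanged. For each move of the route we choose a junction edge that
makes it, with a uniformly random ordinary label of the appropriate side.
These edges, other than the first and the last, are called {\it inner edges}.
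The first inner edge is the {\it terminal} of the loop.

Finally we join consecutive junction edges by walks from level $0$ to level
$\ell-1$ inside the intervening chambers. These {\it bridges} are chosen
independently and uniformly among the walks with the required endpoints. They
exist by Lemma \ref{chamber}(1).

The property of the route that we need is this. The move of each inner edge is
obtained from another move, its {\it source}, by translating on the opposite
side by $a$ or $b$; and the translating element is independent of the source
and of the label.
\end{para}

\begin{para}\label{domination}
By Lemma \ref{chamber}(1), the law of the first $11Q$ steps of a bridge with
given endpoints is at most twice the law of the free walk. The same holds for
its last $11Q$ steps and the backward free walk.

The {\it head} of a loop is the part which starts at the last vertex of the
passage and ends at level $10Q$ of the bridge following the first edge of the
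route. The {\it tail} starts at level $10Q$ of the bridge preceding the last
edge of the route, and ends at the first vertex of the passage. The part
between the head and the tail is the {\it middle}. Each vertex of the middle
lies on a bridge, within $11Q$ steps of an inner edge.

The first edge of the route is uniformly distributed among the junction edges
of its side that leave $C_{h_j}$. With Lemma \ref{chamber}(1), this shows that
the law of the head is at most a constant times that of a free walk. Likewise
the law of the tail is at most a constant times that of a backward free walk.
\end{para}

\begin{lemma}\label{spread}
Choose a random loop for every passage.
\begin{enumerate}[(1)]
\item The expected number of loops traversing a given ordinary edge is $O(s)$.
\item Let $\calp$ be a set of passages, and let $f$ be a function from the
  junction edges to $[0,1]$ with $\|f\|_1\le\lambda|F|$. The expected sum of
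  $f$ over the inner edges of the loops of the passages in $\calp$ is
  $O(s\lambda(|\calp|+\|f\|_1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both free walks preserve the counting measure on ordinary edges. So the
expected number of extended passages containing a given ordinary edge is
$O(s)$. A move is made by at most $D$ junction edges and at most $s\ell$
special edges. Hence the expected number of extended passages making a given
move is $O(sD)$, and the expected number visiting a given chamber is $O(sDn)$.

The first move of a route, its last move, and each of the sources is of one of
two kinds. Either it is the reverse of a move of the extended passage, or it
has a uniformly random index and begins or ends at an element that the
extended passage visits. So a given move occurs in these roles $O(sD)$ times
on average. Translation by an independent random element preserves this bound.
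Since the labels are uniform, each junction edge is used $O(s)$ times on
average. The bound for the edges of the bridges follows from
\ref{domination}. This proves (1).

For (2), fix a label and an index. The junction edges with these data
correspond to the elements of $F$. Let $f_0$ be the restriction of $f$ to
them. For $h\in F$, let $\nu(h)$ be the expected number of inner edges with
these data, in the loops of $\calp$, whose source begins at $h$. We have just
seen that $\|\nu\|_\infty=O(s)$. By (\ref{mixing}), these edges contribute
$$\langle\Av\nu,f_0\rangle\le
\lambda\big(\|\nu\|_\infty\|\nu\|_1+\|f_0\|_1\big)+\lambda\|\nu\|_1$$
to the expected sum. Now add over all labels and indices.
\end{proof}

\begin{definitions}\label{stray}
For each passage we choose $s$ independent random loops, its {\it candidates}.
A candidate is {\it clear} if it traverses no corner twice and shares no
corner with a candidate of another passage.

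Let $A$ be a set of vertices. A sequence of vertices {\it falls into} $A$ if
it has three consecutive terms $z,z',z''$ with $z,z'\notin A$ and $z''\in A$.
A candidate {\it strays into} $A$ if
\begin{enumerate}[(i)]
\item its head, or its tail read backward, falls into $A$; or
\item its middle meets $A$; or
\item its terminal is also the terminal of another candidate that meets $A$.
\end{enumerate}
A vertex $v\in A$ is {\it spoiled for} $A$ if more than $s/10$ candidates of
passages having $v$ as an interior vertex stray into $A$.

We need a second version of this notion inside a chamber. Let $K$ be a set of
vertices of levels greater than $t$ in a chamber $C_g$. An edge {\it points
to} $K$ if it is the first edge of a walk of one or two internal edges that
ends in $K$. We call $K$ {\it $t$-closed} if each vertex of $C_g-K$ of level
greater than $t$ has at most one outgoing edge pointing to $K$.

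Suppose that the last edge of a passage is an internal edge out of a vertex
$v\in C_g$ of level $t$. In any candidate of this passage, the vertices that
follow $v$, up to level $\ell-1$, lie in $C_g$. We call this sequence its {\it
run} from $v$. The vertex $v$ is {\it blocked by} $K$ if more than $s/10$
candidates have a run from $v$ that falls into $K$.
\end{definitions}

\begin{proposition}\label{choice}
The candidates can be chosen so that
\begin{enumerate}[(1)]
\item every passage has a clear candidate;
\item for every small closed configuration $(X,Y)$, at most
  $|Y|/10+\eta n|X|$ vertices are spoiled for $\tX\cup Y$; and
\item every $t$-closed set $K$ blocks at most $|K|$ vertices of level $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard the candidates of the passages that start in a given chamber as one
random variable. A candidate makes at most $12$ moves, so it stays within
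distance $6$ in $F$ of any chamber it visits. We list events to be avoided,
giving each a {\it size} $w\ge1$.

{\it Overloaded edges} $(w=1)$. Call an ordinary edge {\it overloaded} if more
than $\sqrt D$ candidates traverse it. The expected number is $O(s^2)$ by
Lemma \ref{spread}(1). So by \ref{chernoff} a given edge is overloaded with
probability at most $2^{-\sqrt D}$.

{\it Passages without a clear candidate} $(w=1)$. For each passage, consider
the event that it has no clear candidate, although no edge that its loop could
traverse is overloaded. Condition on the candidates of the other passages. We
may assume that they overload no such edge. Build a candidate piece by piece,
as in \ref{random loop}. By \ref{domination}, each new corner is formed by one
step of a walk whose law is at most a constant times that of a free walk,
forward or backward. Of the $d$ choices for that step, $O(\sqrt D)$ give a
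corner that belongs to another candidate or to an earlier piece. No piece
visits a level twice. So the candidate is clear with probability at least
$1/2$, and the event has probability at most $2^{-s}$.

{\it Failures of} (2). Divide the chambers meeting $A=\tX\cup Y$ into classes,
by joining those at distance at most $100$ in $F$. Each class defines a small
closed configuration, and a vertex is spoiled for $A$ if and only if it is
spoiled for the part of $A$ in its own class. We may therefore restrict
attention to configurations with one class. For such a configuration, set
$w=|X|+|Y|$. Consider the event that (2) fails, although no edge meeting $A$
is overloaded.

Let $u$ be the least integer greater than $|Y|/10+\eta n|X|$. Then $u\ge w/10$
and $|A|=O(u/\eta)$. Fix a set of $u$ vertices of $A$, and let $\calq$ be the
set of candidates of the passages having one of them as an interior vertex.
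Then $|\calq|\le2s^2Du$. A passage has at most three interior vertices. So if
all $u$ vertices are spoiled, at least $su/30$ members of $\calq$ stray into
$A$.

Since $A$ is closed, a free walk falls into $A$ at a specified position with
probability at most $(2/d)^2$. So by \ref{domination} a candidate satisfies
(i) with probability $O(D^{-2})$. To treat (ii), fix a direction and a number
of steps at most $11Q$. For a junction edge $b$, let $f(b)$ be the probability
that the free walk from $b$ in that direction is in $A$ after that number of
steps. Then $\|f\|_1\le D|A|$. By \ref{domination} and Lemma
\ref{spread}(2), the expected number of members of $\calq$ satisfying (ii) is
$O(D^2\lambda u/\eta)$. Thus the expected number satisfying (i) or (ii) is at
most $u$. These events are independent for different candidates.

To treat (iii), condition on the candidates outside $\calq$. We may assume
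that they overload no edge meeting $A$, so that at most $D^2|A|$ of them meet
$A$. Make a list of the terminals of these. Reveal the members of $\calq$ one
at a time, adding their terminals to the list, and record a {\it hit} whenever
the terminal is already there. The number of members of $\calq$ satisfying
(iii) is at most twice the number of hits. The final list always has at most
$2D^2|A|$ entries. Lemma \ref{spread}(2), applied to its indicator function,
shows that the sum of the conditional probabilities of the hits is always
$O(D^3\lambda u/\eta)$, and hence at most $u$.

If $su/30$ members of $\calq$ stray, then either $su/90$ of them satisfy (i)
or (ii), or there are $su/90$ hits. By \ref{chernoff}, and since
$\binom{|A|}u\le n^u$, our event has probability at most
$2n^u2^{-su/90}\le2^{-sw/1000}$.

{\it Failures of} (3). The empty set blocks no vertex, so let $w=|K|\ge1$. A
run from a vertex of level $t$ falls into a $t$-closed set with probability at
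most $\ell/d^2$, and $s^2d$ candidates have a run from a given vertex. By
\ref{chernoff}, the probability that $K$ blocks $w+1$ vertices is at most
$n^{w+1}2^{-s(w+1)/10}$.

Every event of size $w$ in our list has probability at most $2^{-sw/1000}$.
There is a constant $C_0$, independent of $n$ and $p$, such that each event of
size $w$ involves at most $n^{C_0}w$ variables, and each variable is involved
in at most $n^{C_0w}$ events of size $w$. For the failures of (2) this holds
because a graph of valence at most $r$ has at most $(er)^w$ connected sets of
$w$ vertices through a given vertex. Since $s$ grows faster than $\log n$, the
condition of \ref{LLL} holds with $\zeta=n^{-C_0}$.
\end{proof}

\begin{para}\label{system}
Fix candidates as in Proposition \ref{choice}, and select a clear candidate
for each passage. The selected loops traverse each special corner once and
each ordinary corner at most once. Regard each of them as beginning with its
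terminal, and concatenate all those that have the same terminal, in any order.
This does not change the set of corners traversed, and so gives a circuit
system in $G$. Every terminal is a junction edge. Hence there are at most
$DN/\ell$ circuits, where $N=\ell n|F|$ is the number of vertices of $G$.
\end{para}

\section{Removing vertices}\label{removal}

We use the circuit system of \ref{system}. By {\it the loop of} a special
corner we mean the selected loop of the passage that contains it.

\begin{para}\label{observe}
Suppose that a selected loop does not stray into $A$. Then its middle misses
$A$, and so does every other loop in its circuit. If two consecutive vertices
of its head lie outside $A$, then so do all later vertices of the head. The
same holds for the tail, read backward.

A passage extends at most three steps in either direction from an interior
vertex $v$. So if the four vertices of the loop that follow $v$ lie outside
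$A$, then the loop misses $A$ from the vertex after $v$ to the end of the
head. The corresponding statement holds for the four vertices that precede
$v$.
\end{para}

\begin{lemma}\label{thin}
Let $(X,Y)$ be a small closed configuration with $|Y|>100\eta n|X|$. Then
there is a vertex $v\in Y$, removable from $A=\tX\cup Y$, such that
$A-\{v\}$ is closed.
\end{lemma}

\begin{proof}
By Lemma \ref{leading}, at most $0.71|Y|$ vertices of $Y$ have three or more
edges leading to $A$. By Proposition \ref{choice}(2), at most $0.11|Y|$ are
spoiled. Choose $v\in Y$ of neither kind. Then $A-\{v\}$ is closed. Every
$A$-edge at $v$ leads to $A$, so conditions (1) and (2) of \ref{removable}
hold.

Consider a special corner at $v$ that contains no $A$-edge. Call it {\it
exceptional} if one of its two edges leads from $v$ to $A$, and the next edge
of its loop in that direction also leads to $A$, from the other endpoint $z$
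of the first. As $z\notin A$ and $A$ is closed, there are at most four
possibilities for this pair of edges. The pair is a corner at $z$, which is
traversed at most once. So there are at most four exceptional corners.

If the corner is not exceptional, then the four vertices on either side of $v$
in its loop lie outside $A$. If in addition its loop does not stray into $A$,
then by \ref{observe} the corner is not engaged. Since $s/10+4\le s-3$,
condition (3) holds.
\end{proof}

\begin{lemma}\label{thick}
Let $(X,Y)$ be a small closed configuration with $|Y|\le100\eta n|X|$. Then by
successively deleting removable vertices from $A=\tX\cup Y$ one can obtain a
set with at most $400\ell\eta n|X|/\theta$ elements.
\end{lemma}

\begin{proof}
Call a vertex of $\tX$ a {\it seed} if it is spoiled for $A$, or if some
external edge leads from it to $A$. By Lemma \ref{leading} and Proposition
\ref{choice}(2) there are at most $300\eta n|X|$ seeds. We treat the chambers
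indexed by $X$ one after another. In a chamber with $\sigma$ seeds we shall
leave at most $\ell\sigma/\theta$ vertices, which will prove the lemma. If
$\sigma>\theta n$ we leave the whole chamber. Suppose then that
$\sigma\le\theta n$.

We process the levels of the chamber in the order $t=\ell-1,\dots,0$. Let $K$
be the set of vertices that have been kept at levels greater than $t$. We keep
a vertex of level $t$ if it is a seed, if at least two of its outgoing edges
point to $K$, or if it is blocked by $K$. We delete the other vertices of
level $t$. By construction, $K$ is always $t$-closed.

Suppose that $K\ne\emptyset$ and $7|K|\le D^2\theta n$. We claim that fewer
than $2|K|$ vertices of level $t$ have two edges pointing to $K$. Otherwise
take $2|K|$ such vertices. For each, take two walks of length at most $2$ with
different first edges, stopped at their first vertices in $K$. The union of
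these walks with $K$ has at most $7|K|$ vertices. Counting outgoing edges
shows that it has at least $|K|$ more edges than vertices. This contradicts
Lemma \ref{chamber}(2).

By the claim and Proposition \ref{choice}(3), at most $3|K|$ vertices other
than seeds are kept at level $t$. Since $7\cdot4^\ell\sigma\le D^2\theta n$,
induction shows that at most $4^\ell\sigma\le\ell\sigma/\theta$ vertices are
kept in all.

It remains to show that each deleted vertex $v$, of level $t$, is removable
from the set $A^*\subset A$ that is present when it is deleted. As $v$ is not
a seed, no external edge at $v$ is an $A^*$-edge. An outgoing internal
$A^*$-edge ends in $K$, so there is at most one. Thus conditions (1) and (2)
of \ref{removable} hold.

Consider a special corner at $v$ that contains no $A^*$-edge. All vertices of
the chamber of level less than $t$ are still present, so the incoming edge of
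the corner is external. It does not lead from $v$ to $A$, and so the four
vertices preceding $v$ in the loop lie outside $A$. Setting aside at most
$s/10$ corners, we may assume that the loop does not stray into $A$. If the
outgoing edge is also external, then \ref{observe} shows that the corner is
not engaged.

Otherwise the outgoing edge is internal, and is the last edge of the passage.
Let $z_1,z_2,\dots$ be the run of the loop from $v$. We have $z_1\notin K$. If
$z_2\in K$, then the edges from $v$ to $z_1$ and from $z_1$ to $z_2$ both
point to $K$. These edges are then uniquely determined, so this happens for at
most one corner. As $v$ is not blocked, the run falls into $K$ for at most
$s/10$ corners. For every other corner the run misses $K$, and so consists of
vertices that have been deleted. Its last vertex is not a seed. Hence the
junction edge that follows does not lead to $A$, and the next two vertices of
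the head lie outside $A$. By \ref{observe}, the circuit has no other corner at
a vertex of $A^*$.

Thus at most $s/5+1\le s-3$ of the corners under consideration are engaged,
and condition (3) holds.
\end{proof}

\begin{proposition}\label{reducible}
Every non-empty set $A_0$ of at most $|F|/n^3$ vertices of $G$ is reducible.
\end{proposition}

\begin{proof}
Let $(X,Y)$ be the configuration given by Lemma \ref{closure}. Apply Lemma
\ref{thin} repeatedly until $|Y|\le100\eta n|X|$, and then apply Lemma
\ref{thick}. The number of vertices that remain is at most
$$400\ell\eta n|X|/\theta\le10400\,\ell\eta|A_0|/\theta^2
=10400\,\ell\theta|A_0|<|A_0|.\qedhere$$
\end{proof}

\section{Proofs of the main theorems}\label{end}

\begin{proof}[Proof of Theorem \ref{genus}]
Fix one value of $n$ that is large enough for Sections
\ref{graph}--\ref{removal}. This fixes $D$ and $s$. The order of
$F=\SL_3(\ZZ/p\ZZ)$ is comparable to $p^8$. So by Bertrand's postulate there
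is a constant $C_1$ such that for every $k$ we can choose $p$, larger than any
fixed bound, with
$$2kn^3\le|F|\le C_1k.$$
Let $G$ be the graph of Section \ref{graph}, on $N=\ell n|F|$ vertices, with
the circuit system of \ref{system}. By Propositions \ref{reducible} and
\ref{criterion} there is a hyperbolic admissible filling $M$ whose systolic
genus is greater than $k$, and for which
$$\vol M\le2C_DN\le(2C_DC_1\ell n)\,k.$$
By (\ref{betti}) and \ref{system} we have $b_1(M)\ge(D-1-D/\ell)N>k$.
\end{proof}

The deduction of Theorem \ref{main} follows Baumslag and Shalen \cite{BS}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be given by Theorem \ref{genus}, and suppose that some subgroup of
$\pi_1(M)$ of rank at most $k$ is not free. By Grushko's theorem it has a
non-cyclic, freely indecomposable free factor $H$ of rank at most $k$. As
$b_1(M)>k$, the subgroup $H$ has infinite index. By Scott's theorem
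\cite{Scott}, the corresponding cover of $M$ has an irreducible compact core
$Z$. Its boundary is non-empty because the cover is non-compact, and is
incompressible because $H$ is non-cyclic and freely indecomposable. A
component of $\partial Z$ has genus at most $b_1(Z)\le k$. It is not a sphere,
since $Z$ is not a ball, and it is not a torus, since $M$ is closed and
hyperbolic. This contradicts the bound on the systolic genus. Hence $\pi_1(M)$
is $k$-free. The lower bound for $V_k$ was recalled in the introduction.
\end{proof}

\end{document}
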